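\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exmp}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SP}{\mathbb{S}}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Complexity of $2$-Arrangements and Polygonal Links]
{The Complexity of Complements of\\ $2$-Arrangements and Polygonal Links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{arrangement, link, stick number, triangulation, hyperbolic volume,
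polynomial partitioning}

\begin{abstract}
We show that the complement of $n$ transverse planes in $\R^4$ has the
homotopy type of a complex with $n^{3/2+o(1)}$ simplices, and that the
exponent $3/2$ is optimal. The upper bound comes from a theorem about all
links: a polygonal link with $n$ edges is a subcomplex of a triangulation
of $\SP^3$ with $n^{3/2+o(1)}$ tetrahedra. As a consequence, $3/2$ is the
optimal exponent for bounding the hyperbolic volume of a link by its stick
number.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The $2$-arrangements of Goresky and MacPherson~\cite{GM} are real analogues
of complex hyperplane arrangements. In $\R^4$, such an arrangement $\A$
consists of $n$ pairwise transverse planes through the origin. Equivalently,
it is a configuration of skew lines in $\mathbb{RP}^3$, or a link $L(\A)$ of
great circles in $\SP^3$, see~\cite{VV, Wa}. Ziegler~\cite{Z} discovered that
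the homotopy type of the complement $X(\A)$ is not determined by $n$.
Matei and Suciu~\cite{MS} classified these homotopy types for $n\le 6$, and
found characteristic varieties of a kind that no complex arrangement can have.

We ask how complicated the homotopy types become as $n$ grows. Define the
{\em complexity} $c(X)$ of a space to be the least number of simplices in a
simplicial complex homotopy equivalent to it. For a complex arrangement in
$\C^2$, this number grows linearly with $n$. For an arbitrary $2$-arrangement,
a link diagram gives $c(X)=O(n^2)$. Choosing a better diagram does not help:
any two components of $L(\A)$ are linked, so every diagram has at least
$n(n-1)$ crossings.

The correct exponent lies halfway between (see Theorem~\ref{thm:extremal}).

\begin{thm} \label{thm:A}
Let $c_n$ be the largest complexity of the complement of a $2$-arrangement
of at most $n$ planes in $\R^4$. There is a constant $C$ such that,
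for all $n\ge 2$,
\[
C^{-1}n^{3/2}\le c_n\le n^{3/2}e^{C\sqrt{\log n}}.
\]
\end{thm}

The upper bound is a special case of a theorem about arbitrary knots and
links (see Theorem~\ref{thm:upper}).

\begin{thm} \label{thm:B}
Every polygonal link in $\R^3$ with $n$ edges is a subcomplex of a
triangulation of $\SP^3$ with at most $n^{3/2}e^{C\sqrt{\log n}}$ tetrahedra,
where $C$ is an absolute constant.
\end{thm}

Thus a hyperbolic link with stick number $n$ has volume at most
$n^{3/2+o(1)}$. For any link, the same bound holds for the logarithms of the
determinant and of the Mahler measure of the Alexander polynomial. Read in
the other direction, the theorem bounds stick numbers from below: an
alternating hyperbolic link with $\tau$ twist regions needs $\tau^{2/3-o(1)}$
sticks. Negami's bound~\cite{Ne} has the order of the square root of the
crossing number.

The lower bound in Theorem~\ref{thm:A} comes from an explicit family
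(see Theorem~\ref{thm:lower}). Write $v_8=3.66\dots$ for the volume of the
regular ideal octahedron.

\begin{thm} \label{thm:C}
For every large $n$, there is a $2$-arrangement of at most $n$ planes in
$\R^4$ whose link is hyperbolic, of volume at least
$\bigl(\frac{4v_8}{3\sqrt3}-o(1)\bigr)\,n^{3/2}$.
\end{thm}

So links of $2$-arrangements are, up to a factor $n^{o(1)}$, as complicated
as any links made of $O(n)$ sticks. The exponent in Theorem~\ref{thm:B} is
also optimal for knots, see Proposition~\ref{prop:knots}.

To our knowledge, the best earlier bound in Theorem~\ref{thm:B}, and the best
earlier bound for volume in terms of stick number, was the quadratic one
obtained from a diagram, as in Hass, Lagarias, and Pippenger~\cite{HLP}.
Our tetrahedra are curved. For convex pieces, Chazelle~\cite{Ch} showed that
a polyhedron may need a quadratic number. Even-Zohar, Hass, Linial, and
Nowik~\cite{EHLN} proved a volume bound $O(n\log n)$ for the special class of
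knots with $n$ petals. For {\em random} polygons, W.~Thurston suggested the
order $n^{3/2}$ on heuristic grounds, in a 2011 answer on MathOverflow; see
the survey~\cite{EZ}.

The proof of Theorem~\ref{thm:B} cuts space recursively along algebraic
surfaces. For this we use Guth's version~\cite{Gu} of the polynomial
partitioning of Guth and Katz~\cite{GK}. The recursion is modeled on the one
by which Aronov and Sharir~\cite{AS} eliminate depth cycles among $n$ lines
with about $n^{3/2}$ cuts. The new difficulty is to reassemble the pieces.
The two sides of a cut induce different triangulations on it, and their
overlay may have quadratic size. We avoid the overlay by interpolating between
the two triangulations across a collar, at nearly linear cost. This step
adapts Preparata's trapezoid method for point location~\cite{Pr}.

The examples in Theorem~\ref{thm:C} build on Walsh's observation~\cite{Wa}
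that two-bridge knot complements are covered by complements of great circle
links. Her links have volume $O(n\log n)$. We add layers of Hopf circles to
them, so as to imitate the cubical grid of lines familiar from the study
of depth cycles~\cite{CEG}.

In \S\ref{sec:prelim}, we compare several measures of complexity and list the
facts we need about semialgebraic sets. In \S\ref{sec:surfaces}, we
interpolate between triangulations of a surface. In \S\ref{sec:blocks}, we
construct the recursive partition, and in \S\ref{sec:upper} we turn it into a
triangulation. In \S\ref{sec:dihedral}, we construct the arrangements of large
volume. The consequences are drawn in \S\ref{sec:consequences}.

\section{Arrangements, Polygons, and Volumes}
\label{sec:prelim}

This section fixes notation and records the standard results used later.

\subsection{}
For a link $L\subset\SP^3$, let $s(L)$ be its {\em stick number}, the least
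number of edges in a polygonal link in $\R^3$ equivalent to $L$. Let $t(L)$ be
the least number of tetrahedra in a triangulation of $\SP^3$ having $L$ as a
subcomplex. The complement $X(\A)$ of a $2$-arrangement retracts radially
onto $\SP^3\setminus L(\A)$.

\begin{prop} \label{prop:sticks}
If $\A$ has $n$ planes, then $s(L(\A))\le 4n$.
\end{prop}

\begin{proof}
Choose a basis $u_1,\dots,u_4$ of $\R^4$ whose convex hull misses all the
planes, and put $u_0=-\sum u_i$. The simplex $[u_0,\dots,u_4]$ has the origin
in its interior, so its boundary is radially identified with $\SP^3$. Each
plane meets this boundary in a convex polygon missing the facet
$[u_1,\dots,u_4]$, hence having at most $4$ sides. The linear projection along
$u_0$ maps the union of the other four facets homeomorphically onto a
tetrahedron in $\R^3$.
\end{proof}

\subsection{} \label{subsec:volume}
Let $\|M\|$ denote the simplicial volume of a compact orientable $3$-manifold
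whose boundary is a (possibly empty) union of tori. Write $\|L\|$ for that of
the exterior of $L$. We use the following properties, see~\cite{Gr, Th, So}.
Simplicial volume is at most the number of tetrahedra in a triangulation. It
is multiplicative under finite covers, and it does not increase under Dehn
filling. It is additive under connected sums and under gluing along
incompressible tori. If $L$ is hyperbolic, then $\vol(L)=v_3\|L\|$, where
$v_3$ is the volume of the regular ideal tetrahedron.

\begin{prop} \label{prop:compare}
There is a constant $C$ such that $\|L\|\le C\,t(L)$ and
$c(\SP^3\setminus L)\le C\,t(L)$ for every link $L$. If $L$ is hyperbolic,
then also $\vol(L)\le C\,c(\SP^3\setminus L)$.
\end{prop}

\begin{proof}
After two barycentric subdivisions, the exterior of $L$ is a subcomplex. This
gives the first two inequalities. For the third, we use the theorem of
Cooper~\cite{Co}, extended to the cusped case by Delzant and
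Potyagailo~\cite{DP}: if the group of a hyperbolic $3$-manifold of finite
volume has a presentation with $r$ relators, each of length at most $3$, then
the volume is $O(r)$. A simplicial complex with $r$ triangles provides such a
presentation.
\end{proof}

\subsection{} \label{subsec:semialg}
Let $B\ge2$. A semialgebraic set has {\em format} at most $B$ if it is defined
by a Boolean combination of sign conditions on at most $B$ polynomials of
degree at most $B$. In a fixed dimension, cylindrical decomposition gives the
following polynomial bounds, see \cite[Chapters 5, 11, 12]{BPR}, and
also~\cite{BNZ}.

\begin{enumerate}
\item A set of format at most $B$ has $B^{O(1)}$ connected components. Its
boundary, its linear projections, and every union of its components have
format $B^{O(1)}$.

\item A subset of the plane of dimension at most $1$ and format at most $B$
is a disjoint union of $B^{O(1)}$ points, vertical intervals, and graphs of
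continuous functions on intervals.

\item Let $S\subset\R^3$ be compact, and let $S_1,\dots,S_B$ be closed subsets,
all these sets being of format at most $B$. There are a simplicial complex $K$
in $\R^3$ with $B^{O(1)}$ simplices, and a homeomorphism $h:|K|\to S$ whose
graph has format $B^{O(1)}$, such that each $h^{-1}(S_i)$ is a subcomplex.
\end{enumerate}

By (a), both $h$ and $h^{-1}$ take sets of format at most $B$ to sets of
format $B^{O(1)}$.

\section{Cell Decompositions of Surfaces}
\label{sec:surfaces}

We show here that two triangulations of a surface, with edges of low format,
can be joined across a collar using a nearly linear number of cells.

\subsection{} \label{subsec:size}
By a {\em decomposition} we mean a finite regular CW decomposition. Its
{\em size} is the number of pairs $(e,f)$, where $f$ is a $2$-cell and $e$ is
an edge of $f$. Size is subadditive when decompositions are glued along
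subcomplexes.

In a $3$-manifold, a pair $(e,f)$ extends to a full flag of cells in at most
$4$ ways. Hence the barycentric subdivision of a decomposition of size $N$ is
a triangulation with at most $4N$ tetrahedra.

\begin{lem} \label{lem:step}
Let $T$ be a decomposition of a closed surface $\Sigma$, and let $T'$ be a
subdivision of $T$ with $m$ edges. Then $\Sigma\times[0,1]$ has a
decomposition of size at most $8m$ which restricts to $T$ and $T'$ on the two
ends, and in which $v\times[0,1]$ is an edge for every vertex $v$ of $T$.
\end{lem}

\begin{proof}
Take the cells of $T\times\{0\}$, $T\times(0,1)$, and $T'\times\{1\}$. The
$2$-cells in each end contribute at most $2m$ to the size. The $2$-cells
$e\times(0,1)$ contribute at most $3m+m$.
\end{proof}

\begin{prop} \label{prop:collar}
Let $\Sigma\subset\R^3$ be a closed surface, not necessarily connected, of
format at most $B$. Let $T$ and $T'$ be triangulations of $\Sigma$ with at most
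$m$ edges each, every edge being of format at most $B$. Let $V$ be a set of
common vertices. Then $\Sigma\times[0,1]$ has a decomposition of size at most
$B^{O(1)}m\log m$ which restricts to $T$ and $T'$ on the two ends, and has
$V\times[0,1]$ as a subcomplex.
\end{prop}

\begin{proof}
We join $T$ to $T'$ by a chain of $O(\log(Bm))$ decompositions of $\Sigma$.
Each will have $B^{O(1)}m$ edges and contain $V$ among its vertices, and of
any two consecutive ones, one will subdivide the other. Stacking the products
given by Lemma~\ref{lem:step} then proves the proposition.

Use \S\ref{subsec:semialg}(c) to identify $\Sigma$ with $|K|$. The edges of
$T$ and $T'$ now have format $B^{O(1)}$. Choose a function $x:|K|\to\R$ which
is linear on each simplex and injective on the vertices. Draw each triangle of
$K$ in a plane with coordinates $(x,y)$. A {\em trapezoid} is a subset of one
triangle of the form
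\[
\{a<x<b,\ f(x)<y<g(x)\},
\]
where $f$ and $g$ are continuous on $[a,b]$, and $f<g$ on $(a,b)$. The closure
of a trapezoid is a closed disk.

\smallskip
{\em Step 1: Trapezoids.}
Let $\Gamma$ be the union of the $1$-skeleta of $T$ and $K$. Distinct edges of
$T$ have disjoint interiors, and each meets the $1$-skeleton of $K$ in
$B^{O(1)}$ points and segments. By \S\ref{subsec:semialg}(b), we can make
$\Gamma$ a graph with $B^{O(1)}m$ edges, whose vertices include those of $T$
and $K$, so that each edge lies in one triangle and is either vertical or the
graph of a function of $x$.

From each vertex, in each triangle containing it, draw vertical segments up and
down until they first meet $\Gamma$. Omit a direction if it leaves the triangle
or follows an edge of $\Gamma$. Declare the new endpoints to be vertices.
The result is a subdivision $R$ of $T$, with $B^{O(1)}m$ edges, whose $2$-cells
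are trapezoids. Construct $R'$ from $T'$ in the same way.

\smallskip
{\em Step 2: Slabs.}
Let $\Xi$ be the set of values of $x$ at the vertices of $R$ and $R'$.
By repeatedly inserting medians, we obtain sets
\[
\{\min\Xi,\max\Xi\}=\Xi_0\subset\Xi_1\subset\dots\subset\Xi_r=\Xi,
\qquad r=O(\log(Bm)),
\]
such that $\Xi_{j+1}$ has at most one point in each gap of $\Xi_j$. Here a
{\em gap} is the open interval between two consecutive points.

A {\em $j$-piece} is a nonempty set $e\cap x^{-1}(I)$, where $e$ is a
non-vertical open edge of $R$ and $I$ is a gap of $\Xi_j$. Call this piece
{\em long} if $I\subset x(e)$ and $e$ is not contained in an edge of $K$.

Form $R_j$ from $R$ by adding $x^{-1}(\Xi_j)$ to the $1$-skeleton and erasing
all long $j$-pieces. The vertices of $R_j$ are the vertices of $R$, together
with the endpoints of the remaining $j$-pieces.

We check that $R_j$ is a decomposition. Adding the level sets cuts trapezoids
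into trapezoids. A long piece over $I$ contains no vertex of $R$. So exactly
one trapezoid borders it from above and one from below, and both extend over
all of $I$. Erasing the piece merges them into one trapezoid. Thus all
$2$-cells of $R_j$ are trapezoids, and their corners are vertices.

We count the edges of $R_j$. On an edge of $R$ which is not contained in an
edge of $K$, only the first and last pieces can survive. The level sets meet
each edge of $K$ in at most $|\Xi|$ points. Hence $R_j$ has $B^{O(1)}m$
vertices and non-vertical edges. Each triangle of $K$ contains no more vertical
edges than vertices, so $R_j$ has $B^{O(1)}m$ edges in all.

\smallskip
{\em Step 3: The chain.}
Let $S_j$ be the subdivision of $R_j$ obtained by adding $x^{-1}(\Xi_{j+1})$.
Each non-vertical edge of $R_j$ is cut at most once, so $S_j$ has $B^{O(1)}m$
edges. Every $(j+1)$-piece contained in a long $j$-piece is long. Therefore
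$S_j$ subdivides $R_{j+1}$ as well. Since $x^{-1}(\Xi_0)$ consists of two
vertices of $K$, the decomposition $R$ subdivides $R_0$. We obtain a chain
\[
T,\ R,\ R_0,\ S_0,\ R_1,\ S_1,\ \dots,\ R_r,
\]
and similarly a chain from $T'$ to $R'_r$.

Every $r$-piece outside the edges of $K$ is long, and every vertical edge lies
in $x^{-1}(\Xi)$. So $R_r$ and $R'_r$ have the same $1$-skeleton, namely the
union of $x^{-1}(\Xi)$ and the edges of $K$. Uniting their vertex sets gives
a common subdivision, which joins the two chains.
\end{proof}

\section{Blocks and Polynomial Partitions}
\label{sec:blocks}

We now cut a ball containing a polygonal link into pieces that meet few edges.

\subsection{}
Let $L\subset\R^3$ be a polygonal link with $n\ge3$ edges. In this section and
the next, a quantity is called {\em small} if it is at most
$e^{C\sqrt{\log n}}$ for an absolute constant $C$. A fixed polynomial in small
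quantities is small, and so is $\log n$.

After a slight perturbation, the coordinates of the vertices of $L$ are
algebraically independent. Then any $\binom{D+3}{3}$ vertices impose independent
conditions on polynomials of degree at most $D$. Orient $L$, and assign to each
edge its initial vertex. We see that a nonzero polynomial of degree at most $D$
vanishes identically on fewer than $\binom{D+3}{3}$ edges.

Fix a round ball $\{q_0\ge0\}$ containing $L$ in its interior.

\begin{defn}
A {\em block}, defined by polynomials $q_0,q_1,\dots,q_r$, is a union $\s$ of
connected components of $\{q_0\ge0,\dots,q_r\ge0\}$ with two properties.
\begin{enumerate}
\item At each point of $\s$, the differentials of those $q_i$ which vanish there
are linearly independent.
\item Each point of $L\cap\partial\s$ is interior to an edge of $L$ and lies on
exactly one surface $\{q_i=0\}$, which the edge crosses transversely.
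\end{enumerate}
The {\em weight} $\nu(\s)$ is the number of edges of $L$ that meet $\s$.
\end{defn}

A block is a compact $3$-manifold with corners, and the pair $(\s,L\cap\s)$ hasa collar along its boundary. The set $L\cap\partial\s$ has at most
$\nu(\s)\sum_i\deg q_i$ points.

Let $q$ be a polynomial. For all but finitely many numbers $\delta$, both
$\s\cap\{q\ge\delta\}$ and $\s\cap\{q\le\delta\}$ are blocks. Indeed, it is
enough to avoid the critical values of $q$ on the strata of $\s$ and on the
edges of $L$, and the values of $q$ at the vertices of $L$ and on
$L\cap\partial\s$.

The cuts will be supplied by the following case of Guth's theorem~\cite{Gu}.
The bound on the number of components is classical, see~\cite{BPR}.

\begin{thm} \label{thm:guth}
There is an integer $A\ge2$ with the following property. Given $m$ lines in
$\R^3$ and an integer $D\ge1$, there is a nonzero polynomial $P$ of degree at
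most $D$ such that $\{P\ne0\}$ has at most $AD^3$ connected components, each
meeting at most $Am/D^2$ of the lines.
\end{thm}

\begin{prop} \label{prop:tree}
There is a finite rooted tree of blocks with the following properties.
\begin{enumerate}
\item The root is the ball $\{q_0\ge0\}$. Each block which is not a leaf is the
union of its children, and these have disjoint interiors.
\item Each block has a small number of children, and is defined by a small
number of polynomials of small degree.
\item Each leaf has small weight.
\item The sum of $1+\nu(\s)$ over all blocks in the tree is at most $n^{3/2}$
times a small factor.
\end{enumerate}
\end{prop}

\begin{proof}
Put
\[
D=\max\bigl(A,\lceil e^{\sqrt{\log n}}\rceil\bigr),\qquad
E=\tbinom{D+3}{3},\qquad m_j=n(A/D^2)^j,
\]
and let $k$ be the least integer with $m_k\le1$. Both $D$ and $E$ are small.
Since $D^2/A\ge D$, we have $k\le\sqrt{\log n}+1$.

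We construct {\em principal} blocks of levels $0,\dots,k$, those of level $j$
having weight at most $m_j$. The root is the principal block of level $0$.
Principal blocks of level $k$ are leaves. Empty blocks are always discarded.

Let $\s$ be principal of level $j<k$. Apply Theorem~\ref{thm:guth} to the lines
spanned by the edges meeting $\s$, to get a polynomial $P$. For a generic
$\delta>0$, chosen below, the children of $\s$ are:
\begin{itemize}
\item the blocks $\s\cap\{P^2\ge\delta\}\cap\Omega$, where $\Omega$ runs over
the components of $\{P\ne0\}$;
\item the {\em wall} $W=\s\cap\{P^2\le\delta\}$.
\end{itemize}
There are at most $AD^3$ children of the first kind, each of weight at most
$m_{j+1}$. They are principal of level $j+1$.

The wall may meet as many edges as $\s$ does, but it meets almost all of them
in very short arcs, which can be separated by planes. Among the edges meeting
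$\s$, fewer than $E$ lie in $\{P=0\}$. Let $Q$ be the set of zeros of $P$ on
the others, so that $|Q|\le Dm_j$. As $\delta\to0$, the intersection of those
other edges with $\{P^2\le\delta\}$ shrinks to $Q$.

Choose a linear function $\lambda$ which is injective on $Q$, and put
$p=\max(1,|Q|)$. If $\delta$ is close enough to $0$, then $p-1$ generic level
planes of $\lambda$, separating the points of $Q$, cut $W$ into $p$ slices, each
meeting at most two edges not contained in $\{P=0\}$. Make these cuts in a
balanced binary order. This gives a binary tree of blocks, with root $W$ and
with the slices as leaves.

A union of $i$ consecutive slices has weight at most $E+2i$. So the sum of
$1+\nu$ over the binary tree is at most
\begin{equation} \label{eq:wall}
(2p-1)(E+1)+2p\,(1+\lceil\log_2p\rceil).
\end{equation}

Properties (a) and (c) hold by construction. Every block is defined by at most
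$k+3$ polynomials of degree at most $2D$, which gives (b).

For (d), note that $1\le D^2m_j$ for all $j\le k$, by minimality of $k$.
By \eqref{eq:wall}, a principal block of level $j$, together with the tree of
its wall, contributes at most $m_j$ times a small factor. There are at most
$(AD^3)^j$ such blocks. From $m_{k-1}>1$ we get $D^k\le D A^{k/2}\sqrt n$.
Hence
\[
\sum_{j=0}^k(AD^3)^jm_j=n\sum_{j=0}^k(A^2D)^j
\le (k+1)\,D\,A^{5k/2}\,n^{3/2},
\]
and the factor in front of $n^{3/2}$ is small.
\end{proof}

\section{Triangulations of Polygonal Links}
\label{sec:upper}

The two preceding constructions combine to prove Theorem~\ref{thm:B}.

\begin{thm} \label{thm:upper}
There is a constant $C$ such that $t(L)\le n^{3/2}e^{C\sqrt{\log n}}$ for every
polygonal link $L$ with $n$ edges.
\end{thm}

\begin{proof}
Take the tree of Proposition~\ref{prop:tree}. By \S\ref{subsec:semialg}(a), all
its blocks, and their boundaries, have small format. We first assign a
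triangulation $T_\s$ to each block $\s$.

If $\s$ is a leaf, then $L\cap\s$ also has small format, because $\nu(\s)$ is
small. Let $T_\s$ be a triangulation of $\s$, with $\partial\s$ and $L\cap\s$ as
subcomplexes, given by \S\ref{subsec:semialg}(c). It has a small number of
simplices, each of small format.

If $\s$ has children $\s_1,\dots,\s_p$, put $Y=\bigcup_i\partial\s_i$.
This set has dimension $2$ and contains $\partial\s$.
By \S\ref{subsec:semialg}(c), it has a triangulation $h:|K|\to Y$ in which
$\partial\s$ and all the $\partial\s_i$ are subcomplexes. Insert the points of
$h^{-1}(L\cap Y)$ as vertices, by successive linear stellar subdivisions of $K$.
Let $T_\s$ be the resulting triangulation of $Y$. Its number of edges is at most
$1+\nu(\s)$ times a small factor. Each edge is the image of a segment under
$h$, and so has small format.

Let $\s'$ be a child of $\s$. Both $T_{\s'}$ and $T_\s$ restrict to
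triangulations of $\partial\s'$ having the points of $L\cap\partial\s'$ as
vertices. Proposition~\ref{prop:collar} joins them by a decomposition of the
pair
\begin{equation} \label{eq:collar}
(\partial\s',\,L\cap\partial\s')\times[0,1],
\end{equation}
whose size is at most $1+\nu(\s)$ times a small factor. The number of children
is small as well. Hence there is a single small number $F$ such that $T_\s$ has
size at most $F$ for every leaf $\s$, and such that, for every other $\s$, the
collars \eqref{eq:collar} of all its children have total size at most
$F(1+\nu(\s))$.

We claim that each block $\s$ has a decomposition which agrees with $T_\s$ on
$\partial\s$, contains $L\cap\s$ as a subcomplex, and has size at most
\[
F\sum_{\rho}(1+\nu(\rho)),
\]
where $\rho$ runs over $\s$ and its descendants.

For a leaf, take $T_\s$. Now suppose the claim holds for each child $\s'$ of
$\s$. Attach the collar \eqref{eq:collar} to $\s'$, along the end triangulated
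by $T_{\s'}$. The resulting pair is homeomorphic to $(\s',L\cap\s')$, by a
homeomorphism which maps the free end to $\partial\s'$ by the obvious
identification. So we get a decomposition of $(\s',L\cap\s')$ which agrees with
$T_\s$ on the boundary. The children meet only along their boundaries, and
therefore these decompositions fit together into a decomposition of $\s$.
The bound on its size follows by subadditivity. Note that no bound on the
format of the interior cells is needed, since Proposition~\ref{prop:collar} is
applied only to the triangulations $T_\s$ chosen at the outset.

Finally, apply the claim to the root, add its complement in $\SP^3$ as one
$3$-cell, and take the barycentric subdivision. The theorem follows from
\S\ref{subsec:size} and Proposition~\ref{prop:tree}(d).
\end{proof}

\section{Dihedral Arrangements}
\label{sec:dihedral}

We turn to the lower bound. Our arrangements are invariant under a large
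dihedral group, and we estimate their volume in the quotient.

\subsection{}
Fix integers $k\ge7$ and $h\ge1$, and put $a=k$, $b=k+1$. Write the points of
$\SP^3\subset\C^2$ as
\[
(z,w)=(e^{2\pi i\theta}\cos s,\ e^{2\pi i\phi}\sin s),\qquad
(\theta,\phi)\in\R^2/\Z^2,\quad 0\le s\le\pi/2.
\]
The functions
\[
u=a(\theta+\phi),\qquad v=b(\theta-\phi)
\]
are well defined modulo $1$. Let $G\subset\R^2/\Z^2$ be the subgroup on which
$u$ and $v$ are integers. It has order $2ab$, and acts on $\SP^3$ by translating
$(\theta,\phi)$. Since $a$ and $b$ are coprime, an element of $G$ with
$\theta=0$ or $\phi=0$ is trivial. Hence the action is free.

Let $\iota(z,w)=(\bar z,\bar w)$, and let $\widetilde G$ be the group of order
$4ab$ generated by $G$ and $\iota$. For each $g\in G$, the involution $g\iota$
fixes a great circle. These circles are disjoint, because $G$ acts freely.

\begin{defn}
Choose $0<s_1<\dots<s_{2h}<\pi/2$. Let $\A_{k,h}$ be the $2$-arrangement whose
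link consists of:
\begin{enumerate}
\item the $2ab$ fixed circles of the involutions $g\iota$;
\item for each odd $j$, the $2a$ circles forming
$\{s=s_j,\ u\equiv\pm\frac14\}$;
\item for each even $j$, the $2b$ circles forming
$\{s=s_j,\ v\equiv\pm\frac14\}$.
\end{enumerate}
\end{defn}

The circles in (b) and (c) are great circles: they lie in planes of the form
$w=\alpha\bar z$ and $w=\alpha z$, respectively. They miss the circles in (a),
on which $u,v\in\frac12\Z$. So $\A_{k,h}$ is indeed a $2$-arrangement, and
\begin{equation} \label{eq:count}
|\A_{k,h}|=2k(k+1)+2h(2k+1).
\end{equation}

We need two results from hyperbolic geometry. Part (a) below is a special case
of \cite[Proposition~3.1]{FKP} and \cite[Theorem~3.10]{FP}. Part (b) is
\cite[Theorem~1.1]{FKP}.

\begin{thm} \label{thm:fkp}
\mbox{}
\begin{enumerate}
\item Take a standard $4$-plat diagram with $\tau\ge2$ twist regions, each
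having at least two crossings. Let $J$ be the link obtained by adding a
crossing circle around each twist region. Then $J$ is hyperbolic, and
$\vol(J)\ge2v_8(\tau-1)$. The crossing circles have disjoint cusp neighborhoods
such that the meridian of the circle around a region with $q$ crossings has
length at least $\sqrt{1+q^2}$.

\item Let $M$ be a hyperbolic $3$-manifold of finite volume. On some of its
cusps, choose slopes of length at least $\ell>2\pi$, measured on disjoint cusp
neighborhoods. Then Dehn filling along these slopes gives a hyperbolic manifold
of volume at least $(1-4\pi^2/\ell^2)^{3/2}\vol(M)$.
\end{enumerate}
\end{thm}

\begin{thm} \label{thm:lower}
The link of $\A_{k,h}$ is hyperbolic, and
\[
\vol(L(\A_{k,h}))\ge
8v_8\,k(k+1)(2h+1)\Bigl(1-\frac{4\pi^2}{k^2+1}\Bigr)^{3/2}.
\]
\end{thm}

\begin{proof}
The quotient of a torus $\{s=\text{const}\}$ by $G$ is $\R^2/\Z^2$, with
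coordinates $(u,v)$, and $\iota$ acts on it by $-1$. So its quotient by
$\widetilde G$ is a sphere with four branch points. We record slopes on this
sphere by their direction vectors in the coordinates $(u,v)$.

The torus bounds two solid tori in $\SP^3$, whose meridian disks embed in the
quotient by $G$. Thus $\SP^3/G$ is a union of two solid tori, with meridians
$(a,-b)$ on the side $s=0$ and $(a,b)$ on the side $s=\pi/2$. Dividing by
$\iota$ turns them into rational tangles with the same slopes. Hence
$\SP^3/\widetilde G$ is a $3$-sphere, and the image of the fixed circles is a
two-bridge link $N$.

The circles of $L(\A_{k,h})$ at level $s_j$ form the preimage of one simple
closed curve $C_j$ on the corresponding sphere. Its slope $\gamma_j$ is $(0,1)$
for odd $j$, and $(1,0)$ for even $j$. Consequently,
$\SP^3\setminus L(\A_{k,h})$ is an unbranched cover of degree $4ab$ of
\[
M=\SP^3\setminus(N\cup C_1\cup\dots\cup C_{2h}).
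\]

Add a curve $C_0$ of slope $\gamma_0=(1,-1)$ at a level below $s_1$, and a
curve $C_{2h+1}$ of slope $\gamma_{2h+1}=(1,1)$ at a level above $s_{2h}$.
Let $\gamma_{-1}$ and $\gamma_{2h+2}$ be the slopes of the two tangles.
The full sequence $\gamma_{-1},\dots,\gamma_{2h+2}$ is
\[
(k,-k-1),\ (1,-1),\ (0,1),\ (1,0),\ \dots,\ (0,1),\ (1,0),\ (1,1),\ (k,k+1).
\]
Consecutive vectors have determinant $\pm1$. So $\gamma_{j+1}$ is obtained from
$\gamma_{j-1}$ by $q_j=|\det(\gamma_{j-1},\gamma_{j+1})|$ half-twists about
$\gamma_j$. This presents $N$ as a $4$-plat with $2h+2$ twist regions, some of
them empty. The $j$-th region has $q_j$ crossings, and $C_j$ is its crossing
circle. At the two ends, $q_0=k$ and $q_{2h+1}=k+1$.

Twisting along the disks bounded by $C_1,\dots,C_{2h}$ does not change the
homeomorphism type of the complement, nor the meridians of $C_0$ and
$C_{2h+1}$. So we may assume that every region has at least two crossings.
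By Theorem~\ref{thm:fkp}(a), the manifold $M\setminus(C_0\cup C_{2h+1})$ is
hyperbolic, of volume at least $2v_8(2h+1)$. Moreover, the meridians of $C_0$
and $C_{2h+1}$ have length at least $\sqrt{k^2+1}>2\pi$. Fill them in by
Theorem~\ref{thm:fkp}(b), and multiply by the degree $4k(k+1)$ of the cover.
\end{proof}

\subsection{}
Now take $h=\lceil k/4\rceil$. By \eqref{eq:count}, the number of planes is
$3k^2+O(k)$. The volume is at least $(4v_8-o(1))k^3$. Choosing the largest $k$
with $|\A_{k,h}|\le n$ proves Theorem~\ref{thm:C}.

\section{Extremal Complexity and Stick Numbers}
\label{sec:consequences}

We finish by comparing the upper and lower bounds, first for arrangements and
then for knots and links.

\begin{thm} \label{thm:extremal}
There is a constant $C$ such that, for all large $n$, each of the following
lies between $C^{-1}n^{3/2}$ and $n^{3/2}e^{C\sqrt{\log n}}$:
\begin{enumerate}
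\item the maximum of $c(X(\A))$, and that of $\|L(\A)\|$, over all
$2$-arrangements of at most $n$ planes in $\R^4$;
\item the maximum of $t(L)$ over all links with $s(L)\le n$, and the maximum of
$\vol(L)$ over the hyperbolic ones.
\end{enumerate}
\end{thm}

\begin{proof}
By Propositions~\ref{prop:sticks} and~\ref{prop:compare}, the upper bounds
follow from Theorem~\ref{thm:upper}, and the lower bounds follow from
Theorem~\ref{thm:C}.
\end{proof}

Enlarging $C$ to cover the remaining values of $n$ gives Theorem~\ref{thm:A}.

Theorem~\ref{thm:upper} also constrains the Alexander polynomial, which for an
arrangement defines the top characteristic variety studied in~\cite{MS}.

\begin{cor}
If $s(L)\le n$, then the determinant of $L$ and the Mahler measure of its
multivariable Alexander polynomial $\Delta_L$ are at most
$\exp(n^{3/2+o(1)})$.
\end{cor}

\begin{proof}
The link group has a presentation with $r=O(t(L))$ relators of length at most
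$3$. On the unit torus, each row of the Alexander matrix has norm at most $3$,
so each minor has modulus at most $3^r$. If $\Delta_L\ne0$, it divides a nonzero
minor. Mahler measure is multiplicative, and is at least $1$ on nonzero integer
Laurent polynomials. So that of $\Delta_L$ is at most $3^r$.

The double branched cover of $L$ has a triangulation with $O(t(L))$ tetrahedra.
The same estimate on minors bounds the order of the torsion in its first
homology, and hence the determinant.
\end{proof}

\begin{cor} \label{cor:alternating}
If a hyperbolic link $L$ has a prime, twist-reduced, alternating diagram with
$\tau$ twist regions, then $s(L)\ge\tau^{2/3-o(1)}$.
\end{cor}

\begin{proof}
By Lackenby's theorem~\cite{La}, $\vol(L)\ge v_3(\tau-2)/2$.
Now apply Theorem~\ref{thm:extremal}(b).
\end{proof}

\begin{exmp}
Let $n\ge4$ be even. Draw $n$ generic great circles on $\SP^2$, and choose the
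crossings so that they alternate. Any two components of the resulting link form
a Hopf link, just as for a $2$-arrangement. The faces of the diagram are convex
polygons with at least three sides. So the diagram is prime and twist-reduced,
with $n(n-1)$ twist regions, and the link is hyperbolic by Menasco's
theorem~\cite{Me}.

Its volume has order $n^2$. By Proposition~\ref{prop:compare} and
Theorem~\ref{thm:A}, a $2$-arrangement with homotopy equivalent complement would
need at least $n^{4/3-o(1)}$ planes. By Corollary~\ref{cor:alternating}, the
link needs at least $n^{4/3-o(1)}$ sticks, while its crossing number gives only
a linear bound.
\end{exmp}

The extremal links above have many components. This is not essential.

\begin{prop} \label{prop:knots}
There are knots with $O(n)$ sticks and simplicial volume at least a positive
constant times $n^{3/2}$.
\end{prop}

\begin{proof}
Let $L$ be a link from Theorem~\ref{thm:C}, realized with at most $4n$ edges.
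Let $L'$ be the union of $L$ and a nearby generic translate. Write
$\Sigma(\cdot)$ for the double branched cover. Over a solid torus containing
two parallel components of $L'$, the manifold $\Sigma(L')$ is an annulus bundle
over the circle. The rest of it is a double cover of the exterior of $L$. The
separating tori are incompressible, so $\|\Sigma(L')\|=2\|L\|$.

Join the components of $L'$ in a chain by disjoint generic segments. A thin box
around each segment meets $L'$ in a trivial two-string tangle. Replace it by
the sum of two rational tangles $1/3$, inserted so that the two components
merge. All the boxes are affine images of one model, so each replacement uses a
bounded number of sticks. We obtain a knot $K$ with $O(n)$ sticks.

Let $M$ be obtained from $\Sigma(L')$ by removing the solid tori lying over the
boxes. Then $\Sigma(K)$ is the union of $M$ with Seifert pieces, each fibered
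over a disk with two exceptional fibers of order $3$. These pieces have
incompressible boundary. Each prime summand of $M$ either has incompressible
boundary, or is a solid torus and has zero simplicial volume.
By \S\ref{subsec:volume},
\[
2\|K\|\ge\|\Sigma(K)\|\ge\|M\|\ge\|\Sigma(L')\|=2\|L\|. \qedhere
\]
\end{proof}

\begin{rem}
Our results determine the exponent, but not the exact order of growth.
The factor $e^{C\sqrt{\log n}}$ comes from balancing the constant lost at each
level of the partition against the cost of triangulating surfaces of degree
$2D$. We do not know whether it can be removed.
\end{rem}

\end{document}
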